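\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\def\BA{{\mathbf A}}
\def\BC{{\mathbf C}}
\def\BH{{\mathbf H}}
\def\BK{{\mathbf K}}
\def\BR{{\mathbf R}}
\def\BZ{{\mathbf Z}}
\def\CA{{\mathcal A}}
\def\CE{{\mathcal E}}
\def\CO{{\mathcal O}}
\def\CS{{\mathcal S}}
\def\eu{{\mathbf{eu}}}
\def\opp{{\mathrm{opp}}}
\def\mMod{\operatorname{\!-mod}\nolimits}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\KZ}{KZ}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
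\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Koszul $q$-Schur algebras for all complex reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the category $\CO$ of a rational Cherednik algebra is standard
Koszul, and that it is the module category of a $q$-Schur algebra built from
the Hecke algebra. The complex reflection group and the parameters are
arbitrary. The Koszul property comes from a canonical positive definite scalar
product that exists on every simple module, unitary or not, and satisfies
K\"ahler identities.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the category $\CO(h)$ of the rational Cherednik
algebra of a complex reflection group $W$, at a parameter $h$. Rouquier
identified it with the module category of a $q$-Schur algebra for symmetric
groups, when $h\notin\frac12+\BZ$, and for $G(d,1,n)$ in a range of parameters
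\cite[Theorems 6.11 and 6.8]{Rou}. For these groups, descriptions without such
restrictions have since been found, and they show that $\CO(h)$ is Koszul. We
prove the following for every $W$ and every $h$ (Theorem \ref{main}).

\smallskip
{\em The category $\CO(h)$ is equivalent, as a highest weight cover of the Hecke
algebra, to the module category of an algebra $\CS(W,h)$ constructed from the
Hecke algebra alone. This algebra is Morita equivalent to a standard Koszul
algebra.}

\smallskip
The second assertion is the deeper one. There is no geometric model available
for a general $W$, and we do Hodge theory on the modules themselves. We regard a
simple module as a projectively flat connection, and look for a harmonic metric.
The module is usually infinite dimensional, so we truncate it and minimize a
norm. The truncation adds a boundary term to the Bochner formula, and this term
turns out to be a square with the right sign.

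\medskip
Harmonic metrics are constructed in \S\ref{secharm} (Theorem \ref{harmonic}).

In \S\ref{secext}, we compute extensions with a finite dimensional differential
graded algebra. It satisfies the K\"ahler identities only after passing to an
associated graded. A conjugation argument shows that this is enough for the
$dd^c$-lemma (Theorem \ref{ddc}), hence for formality.

The Koszul property is deduced in \S\ref{seckoszul} (Theorem \ref{koszul}). It
implies that the characters of simple modules and the radical layers of standard
modules are related by an inversion formula of Kazhdan-Lusztig type.

The algebras $\CS(W,h)$ are defined in \S\ref{secschur}. We obtain along the way
that every Hecke algebra over $\BC$ is Morita equivalent to a positively graded
algebra.

\medskip
For $G(d,1,n)$, Rouquier, Shan, Varagnolo and Vasserot \cite{RSVV} and Losev
\cite{Lo1} identified $\CO(h)$ with a truncated affine parabolic category $\CO$,
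which is Koszul by \cite{SVV}. This proved a conjecture of Chuang and Miyachi.
Webster gave a diagrammatic model \cite{We}. None of this is used here. As far as
we know, the Koszul property was open for exceptional groups.

Outside that series, Hecke endomorphism algebras describing $\CO(h)$ were found
by Du, Parshall and Scott for Weyl groups with equal parameters and $q\neq-1$
\cite{DPS}, and by Lai, Nakano and Xiang in type $D$ under a separation
hypothesis \cite{LNX}. Our \S\ref{secschur} is in the same spirit, and its method
is not new: it combines Rouquier's theory of covers with Losev's idea of
enlarging the Hecke algebra \cite{Lo1,Lo2}.

The pattern of \S\ref{secharm}--\ref{secext} is that of non-abelian Hodge theory
\cite{Siu,Sa,Cor,Si,DGMS}, with the theorem of Kempf-Ness and King \cite{KeNe,Ki}
in place of analysis. See \cite{BhKo,HKKP} for this analogy in general. The
closest work in method is Griffeth's \cite{Gr}. He uses norm-minimizing metrics
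on the finite dimensional simple modules of the Cherednik algebra of a symmetric
group at $t=0$ to give a proof of the $n!$ theorem. For unitary modules, a Hodge
decomposition of the Koszul complex is due to Huang and Wong \cite{HuWo}, building
on Ciubotaru's Dirac operator \cite{Ciu}.

\smallskip
In two respects we do not reach what is known for $G(d,1,n)$. We give no
combinatorial rule for the polynomials in Corollary \ref{inversion}, and our
algebras are only defined in characteristic zero.

\section{Notations}
\label{secnot}

We put $[a,b]=ab-ba$ and $\{a,b\}=ab+ba$. Given $f$ a linear map between finite
dimensional Hilbert spaces, $f^*$ is its adjoint and $\|f\|^2=\Tr(f^*f)$.

\smallskip
Let $W$ be a finite reflection group on a complex vector space $V$, endowed with
an invariant Hermitian scalar product. Let $y_1,\ldots,y_n$ be an orthonormal
basis of $V$ and $x_1,\ldots,x_n$ the dual basis. Let $\CA$ be the set of
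reflecting hyperplanes. Given $H\in\CA$, we denote by $W_H$ its fixator, by $e_H$
the order of $W_H$, by $\varepsilon_{H,j}\in\BC W_H$ the idempotent of the
character $\det^j$, and by $p_H$ the orthogonal projection of $V$ onto $H^\perp$.

A parameter is a family $h$ of complex numbers $h_{H,j}$, where $H\in\CA/W$ and
$j\in\BZ/e_H$. Following the conventions of \cite[\S 5.1]{Rou}, we put
$$\gamma_H=e_H\sum_j(h_{H,j}-h_{H,j-1})\varepsilon_{H,j},\qquad
z=\sum_{H\in\CA}\sum_je_Hh_{H,j}\varepsilon_{H,j},$$
$$\kappa_{ij}=\delta_{ij}+\sum_{H\in\CA}\langle p_Hy_i,x_j\rangle\gamma_H.$$
For the antilinear anti-involution of $\BC W$ given by $w^*=w^{-1}$, we have
\begin{equation}
\label{real}
\kappa_{ij}(h)^*=\kappa_{ji}(\bar h)\quad\text{and}\quad z(h)^*=z(\bar h).
\end{equation}
The Cherednik algebra $\BA$ is the quotient of $T(V\oplus V^*)\rtimes W$ by the
relations $[x_i,x_j]=[y_i,y_j]=0$ and $[y_i,x_j]=\kappa_{ij}$. The element
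$\eu=\sum_ix_iy_i+z$ commutes with $W$ and satisfies $[\eu,x_i]=x_i$ and
$[\eu,y_i]=-y_i$. We denote by $c_E$ the scalar by which $z$ acts on
$E\in\Irr(W)$.

\smallskip
We use the following facts from \cite[\S 2--3]{GGOR}. The category $\CO(h)$ of
finitely generated $\BA$-modules on which $V$ acts locally nilpotently is a
highest weight category, for the order $E>F$ if $c_F-c_E\in\BZ_{>0}$. An object
$M$ is the direct sum of its weight spaces $M_a$ (the generalized eigenspaces of
$\eu$), which are finite dimensional. The standard object $\Delta(E)$ is free over
$\BC[V]$ on $E$, and the costandard object $\nabla(E)$ is cofree over $\Sym(V)$ on
$E$. On $\Delta(E)$ and on its simple quotient $L(E)$, the action of $\eu$ is
semi-simple, with lowest weight $c_E$. The vectors of $L(E)$ killed by $V$ are
those of $L(E)_{c_E}=E$.

The category $\CO(h)$ is a direct sum of subcategories, according to the class of
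the weights in $\BC/\BZ$. In \S\ref{secharm}--\ref{seckoszul}, we denote by $\CO$
one of these summands. All weights are then taken in one class, and $a\le b$
means $b-a\in\BZ_{\ge0}$.

\smallskip
Let $A=\bigoplus_{i\ge0}A_i$ be a graded algebra with $A_0$ semi-simple. A graded
projective resolution is {\em linear} if its $i$-th term is generated in degree
$i$, and dually for injective resolutions. The algebra $A$ is {\em Koszul} if
$A_0$ has a linear projective resolution \cite{BGS}. A quasi-hereditary Koszul
algebra is {\em standard Koszul} if standard modules have linear projective
resolutions and costandard modules have linear injective resolutions \cite{ADL}.

\section{Harmonic metrics}
\label{secharm}

\subsection{Definition}
Let $L$ be a simple object of $\CO$. A {\em metric} on $L$, or on a sum of weight
spaces of $L$, is a $W$-invariant positive definite Hermitian form for which the
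weight spaces are orthogonal. Given a metric on $L$, the operators $x_i$ and
$y_i$ have adjoints.

\begin{defi}
A metric on $L$ is {\em harmonic} if, for all $i,j$, we have
\begin{align}
[x_i,y_j^*]&=[x_j,y_i^*],\tag{H1}\\
[x_i^*,x_j]&=[y_i,y_j^*],\tag{H2}\\
\textstyle\sum_kx_kx_k^*&=\textstyle\sum_ky_k^*y_k.\tag{H3}
\end{align}
\end{defi}

The invariant form of a unitary module is harmonic, since $x_i^*=y_i$ in that
case.

\begin{thm}
\label{harmonic}
Every simple object of $\CO$ has a harmonic metric, unique up to a positive
scalar.
\end{thm}

The proof is given in \S\ref{secproof}.

\subsection{Trace identities}
\subsubsection{}
Given four endomorphisms of a finite dimensional vector space, the Jacobi
identity gives
\begin{equation}
\label{jacobi}
\Tr([a,b][c,d])=\Tr([a,c][b,d])-\Tr([a,d][b,c]).
\end{equation}
Let $U$ be a finite dimensional Hilbert space. Given $G=(G_{ij})$ an $n\times n$
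matrix of endomorphisms of $U$, we put
$$\tr G=\sum_iG_{ii},\quad \|G\|^2=\sum_{i,j}\|G_{ij}\|^2,\quad
\nu(G)=\|G\|^2-\|\tr G\|^2.$$
The next Lemma is a matrix form of the Bochner formula of Siu and Sampson.

\begin{lemma}
\label{bochner}
Let $X_1,\ldots,X_n,Y_1,\ldots,Y_n$ be endomorphisms of $U$ such that
$[X_i,X_j]=[Y_i,Y_j]=0$. Put $K_{ij}=[Y_i,X_j]$,
$$S_{ij}=[X_i^*,X_j]-[Y_i,Y_j^*]\quad\text{and}\quad
T_{ij}=[X_i,Y_j^*]-[X_j,Y_i^*].$$
Then, $\nu(S)+\|T\|^2=2\nu(K)$.
\end{lemma}

\begin{proof}
Put $P_{ij}=[X_i^*,X_j]$, $Q_{ij}=[Y_i,Y_j^*]$ and $R_{ij}=[X_i,Y_j^*]$. We have
$S=P-Q$, $P_{ij}^*=P_{ji}$ and $Q_{ij}^*=Q_{ji}$. By (\ref{jacobi}), we have
$\Tr(P_{ij}P_{ji})=\Tr(P_{ii}P_{jj})$, so $\nu(P)=0$. Likewise, $\nu(Q)=0$. The
same formula gives
\begin{align*}
\Tr(P_{ij}Q_{ji})&=-\Tr(R_{ij}^*R_{ji})+\Tr(K_{ii}^*K_{jj}),\\
\Tr(P_{ii}Q_{jj})&=-\|R_{ij}\|^2+\|K_{ji}\|^2.
\end{align*}
Since $\|T\|^2=2\|R\|^2-2\sum_{i,j}\Tr(R_{ij}^*R_{ji})$, we obtain
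$$\nu(S)=-2\sum_{i,j}\bigl(\Tr(P_{ij}Q_{ji})-\Tr(P_{ii}Q_{jj})\bigr)
=-\|T\|^2+2\nu(K).\qedhere$$
\end{proof}

\subsubsection{}
\label{sectrunc}
Let $M$ be a simple or standard object of $\CO$ and let $N$ be a weight. Put
$M_{\le N}=\bigoplus_{a\le N}M_a$. Let $Y_i$ be the restriction of $y_i$ to
$M_{\le N}$. Let $X_i$ be equal to $x_i$ on $M_a$ for $a<N$, and to $0$ on $M_N$.
The $X_i$'s commute, and so do the $Y_i$'s. We have $K_{ij}=\kappa_{ij}$ on $M_a$
for $a<N$, while $K_{ij}=-X_jY_i$ on $M_N$.

Consider the following elements of $\BC W$:
$$\tau=\sum_i\kappa_{ii},\qquad f=N-z,\qquad g=N-1-z+\tau.$$
The operator $\sum_iX_iY_i$ acts on $M_N$ by $f$, and $\sum_iY_iX_i$ acts on
$M_{N-1}$ by $g$. We put
$$b_N(M)=\sum_{a<N}\Tr_{M_a}\Bigl(\sum_{i,j}\kappa_{ij}^*\kappa_{ij}
-\tau^*\tau\Bigr)+\Tr_{M_{N-1}}(g^*g)-\Tr_{M_N}(f^*f).$$

\begin{lemma}
\label{chern}
We have $b_N(M)=0$.
\end{lemma}

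\begin{proof}
The number $b_N(M)$ is an additive function of the graded character of $M$. So,
we can assume that $M=\Delta(E)$ and $N=c_E+r$, with $r\ge0$. Keep $E$ and $r$
fixed and let $h$ vary. The $W$-modules $M_{c_E+s}=\Sym^s(V^*)\otimes E$ do not
change, and $\kappa_{ij}$, $\tau$, $f$ and $g$ are affine functions of $h$. Put
\begin{multline*}
b(h',h)=\sum_{a<N}\Tr_{M_a}\Bigl(\sum_{i,j}\kappa_{ji}(h')\kappa_{ij}(h)
-\tau(h')\tau(h)\Bigr)\\
+\Tr_{M_{N-1}}\bigl(g(h')g(h)\bigr)-\Tr_{M_N}\bigl(f(h')f(h)\bigr).
\end{multline*}
This function is symmetric, and affine in each variable. By (\ref{real}), we have
$b_N(M)=b(\bar h,h)$.

We have $\sum_{i,j}\Tr_{M_N}(X_iY_jX_jY_i)=\Tr_{M_{N-1}}(g^2)$, hence
$$b(h,h)=\sum_{i,j}\Tr_{M_{\le N}}(K_{ji}K_{ij}-K_{jj}K_{ii}).$$
This vanishes by (\ref{jacobi}). By polarization, $b$ is identically zero.
\end{proof}

\subsection{Proof of Theorem \ref{harmonic}}
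\label{secproof}
Let $L=L(E)$, let $N\ge c_E$ and put $U=L_{\le N}$. We use the operators $X_i$ and
$Y_i$ of \S\ref{sectrunc}. We say that a metric on $U$ is {\em balanced} if
$\tr S=0$.

\subsubsection{}
We show first that $U$ has a balanced metric, unique up to a scalar. This is the
argument of \cite{KeNe,Ki}.

A non-zero graded subspace of $U$ stable under $W$, the $X_i$'s and the $Y_i$'s
contains a non-zero vector killed by $V$. So, it contains $E$ and it is equal to
$U$.

Fix a metric. All others have the form $\langle e^s-,-\rangle$, where $s$ is
self-adjoint, commutes with $W$ and preserves the weight spaces. Let $\phi(s)$ be
the value of $\sum_i(\|X_i\|^2+\|Y_i\|^2)$ for that metric. Given $t\in\BR$, we
have $\phi(ts)=\sum_{\lambda,\mu}e^{t(\lambda-\mu)}n_{\lambda\mu}$. Here,
$n_{\lambda\mu}$ is the sum of the squared norms of the components of the $X_i$'s
and $Y_i$'s going from the $\mu$-eigenspace of $s$ to its $\lambda$-eigenspace.

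If $s$ is not a scalar, then the eigenspace for its smallest eigenvalue is not
stable, so $n_{\lambda\mu}>0$ for some $\lambda>\mu$. The function
$t\mapsto\phi(ts)$ is then strictly convex and tends to $+\infty$ with $t$. By
convexity and compactness of the unit sphere, we have $\phi(s)>\phi(0)$ for all
large enough $s$ of trace zero. So, $\phi$ has a minimum.

The derivative of $\phi(ts)$ at $t=0$ is $-\Tr(s\cdot\tr S)$, and $\tr S$ is itself
self-adjoint, $W$-equivariant and of weight $0$. So, the balanced metrics are the
critical points. They exist, and strict convexity shows that they are
proportional.

\subsubsection{}
We endow $U$ with a balanced metric. Let $\alpha=\sum_iX_i^*X_i$ and
$\beta=\sum_iY_iY_i^*$, viewed as operators on $L_{N-1}$. On $L_N$, we have
$S_{ij}=Y_j^*Y_i-X_jX_i^*$ and $K_{ij}=-X_jY_i$. The cyclicity of the trace gives
\begin{align*}
\|S_{|L_N}\|^2&=\Tr_{L_{N-1}}(\alpha^2+\beta^2-2g^*g),\\
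\|K_{|L_N}\|^2&=\Tr_{L_{N-1}}(\alpha\beta),\qquad
\|\tr K_{|L_N}\|^2=\Tr_{L_N}(f^*f).
\end{align*}
We substitute this in Lemma \ref{bochner}. Since $\tr S=0$, we find
$$\sum_{a<N}\|S_{|L_a}\|^2+\|T\|^2+\|\alpha-\beta\|^2=2b_N(L).$$
By Lemma \ref{chern}, every term on the left is zero. So, (H1) holds on $L_a$ for
$a\le N-2$, (H2) holds on $L_a$ for $a<N$, and $\alpha=\beta$. Also, (H3) holds on
$L_N$, because $\tr S$ vanishes there.

\subsubsection{}
Assume $N>c_E$. Replacing $N$ by $N-1$ subtracts $\alpha-\beta$ from $\tr S$ on
$L_{N-1}$, and does not change it on lower weights. So, the restriction of our
metric to $L_{\le N-1}$ is balanced. Once normalized on $L_{c_E}$, the balanced
metrics on the various $L_{\le N}$ are therefore restrictions of one metric on
$L$, and that metric is harmonic.

Conversely, (H2) and (H3) show that a harmonic metric is balanced on every
$L_{\le N}$. This gives the uniqueness.\qed

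\subsection{Koszul complexes}
Let $M\in\CO$. We put $C(M)=M\otimes\Lambda V^*$. It is the direct sum of the
finite dimensional $W$-modules $C_m(M)=\bigoplus_pM_{m-p}\otimes\Lambda^pV^*$. Let
$\eta_i$ be the exterior product by $x_i$ and $\eta_i^*$ the corresponding
contraction. The operators
$$d=\sum_iy_i\eta_i\quad\text{and}\quad\partial=\sum_ix_i\eta_i^*$$
have square zero, commute with $W$ and preserve $C_m(M)$.

\begin{lemma}
\label{local}
On $M\otimes\Lambda^pV^*$, we have $\{d,\partial\}=\eu+p-z$, where $z$ acts
diagonally. If $M$ is simple and endowed with its harmonic metric, then
$$\{d,\partial^*\}=0\quad\text{and}\quad\{d,d^*\}=\{\partial,\partial^*\}.$$
\end{lemma}

\begin{proof}
We have $\{d,\partial\}=\sum_ix_iy_i+p+\sum_H\gamma_H\otimes n_H$, where
$n_H=\sum_{i,j}\langle p_Hy_i,x_j\rangle\eta_i\eta_j^*$. This is a projector. The
group $W_H$ acts trivially on its kernel and by $\det^{-1}$ on its image. So, the
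diagonal action of $z$ is $z\otimes1-\sum_H\gamma_H\otimes n_H$, and the first
formula follows.

We have $\{d,\partial^*\}=\sum_{i,j}[x_j,y_i^*]^*\eta_i\eta_j$, which is zero by
(H1). Finally,
\begin{align*}
\{d,d^*\}&=\sum_iy_i^*y_i+\sum_{i,j}[y_i,y_j^*]\eta_i\eta_j^*,\\
\{\partial,\partial^*\}&=\sum_ix_ix_i^*+\sum_{i,j}[x_i^*,x_j]\eta_i\eta_j^*,
\end{align*}
and these agree by (H2) and (H3).
\end{proof}

\section{Extensions in category $\CO$}
\label{secext}

\subsection{A differential graded category}
\subsubsection{}
Let $\Lambda=\Lambda(V\oplus V^*)$. We write $\xi_i$ and $\eta_i$ for $y_i$ and
$x_i$ viewed in $\Lambda$, and also for the left multiplication by these
elements. The contractions are denoted by $\xi_i^*$ and $\eta_i^*$.

Given $M,M'\in\CO$ and a weight $m$, we put
$$\Omega_m(M,M')=\bigoplus_{p,q}\bigl(\Hom_\BC(M_{m-p},M'_{m-q})\otimes
\Lambda^pV\otimes\Lambda^qV^*\bigr)^W$$
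and $\hat\Omega(M,M')=\prod_m\Omega_m(M,M')$. We call $m$ the {\em level} and $p+q$
the {\em degree}. These spaces are the morphisms of a graded category, with
$(f\otimes u)(f'\otimes u')=ff'\otimes uu'$. The level of a product is at least
the level of each factor.

\begin{lemma}
\label{central}
Given any parameter $h'$, the element
$\kappa(h')=\sum_{i,j}\kappa_{ij}(h')\eta_i\xi_j$ commutes with all elements of
$\hat\Omega(M,M')$.
\end{lemma}

\begin{proof}
It is a linear combination of $\sum_i\eta_i\xi_i$ and of elements
$w\otimes\omega_H$, where $w\in W_H$ and $\omega_H$ spans
$\Lambda^2(H^\perp\oplus(H^\perp)^*)$. We have $\omega_H\,w^{-1}(u)=\omega_Hu$ for
all $u\in\Lambda$. If $\sum_kf_k\otimes u_k$ is $W$-invariant, then
$\sum_kwf_k\otimes u_k=\sum_kf_kw\otimes w^{-1}(u_k)$. It remains to multiply by
$\omega_H$.
\end{proof}

Let $\theta=\sum_i(x_i\xi_i+y_i\eta_i)\in\hat\Omega(M,M)$. We have
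$\theta^2=\kappa(h)$. So, $D\varphi=\theta\varphi-(-1)^{\deg\varphi}\varphi\theta$
defines a derivation of square zero. Its cycles of degree $0$ are the morphisms
of $\CO$.

\subsubsection{}
\label{secops}
We write $a^\ell$ and $a^r$ for the composition with an operator $a$ on the left
and on the right. Put
$$d_\ell=\sum_iy_i^\ell\eta_i,\quad\partial_\ell=\sum_ix_i^\ell\eta_i^*,\quad
d_r=\sum_iy_i^r\xi_i^*,\quad\partial_r=\sum_ix_i^r\xi_i.$$
We identify $\Lambda V$ with the dual of $\Lambda V^*$ using the bases of
monomials. Then,
$$\Omega_m(M,M')=\bigl(C_m(M)^*\otimes C_m(M')\bigr)^W
=\Hom_W(C_m(M),C_m(M')).$$
With the Koszul sign rule, $d_\ell$ and $\partial_\ell$ act on the second factor
as $d$ and $\partial$, while $d_r$ and $\partial_r$ act on the first one as their
transposes. We have $D=D_0+D_1$, where
$$D_0=d_\ell-\partial_r\quad\text{and}\quad
D_1=\sum_i(x_i^\ell\xi_i-y_i^r\eta_i).$$
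The operator $D_0$ preserves the level and $D_1$ raises it by $1$.

If $m$ is not one of the $c_E$'s, then $\{d,\partial\}$ is invertible on $C_m(M')$
(Lemma \ref{local}), so $(\Omega_m,D_0)$ is acyclic. Fix a weight $N$ at least
equal to all the $c_E$'s in our class. Then, $\prod_{m>N}\Omega_m$ is an acyclic
differential ideal of $\hat\Omega$. We denote by $\Omega$ the quotient. This is a
differential graded (dg) category with finite dimensional morphism spaces.

\subsubsection{}
The complex $(C(\Delta(E)),\partial)$ has homology $E=C_{c_E}(\Delta(E))$, in degree
$0$, since $\Delta(E)$ is free over $\BC[V]$. The same holds for
$(C(\nabla(E)),d)$. So, the projections to level $c_E$ are quasi-isomorphisms
\begin{equation}
\label{lowest}
\begin{aligned}
\Omega(\Delta(E),M)&\to\Hom_W(E,C_{c_E}(M)),\\
\Omega(M,\nabla(E))&\to\Hom_W(C_{c_E}(M),E).
\end{aligned}
\end{equation}

The next Proposition is a form of Etingof's comparison of extensions in $\CO$ and
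in $\BA$-modules \cite{Et1}.

\begin{prop}
\label{ext}
We have $H^i\Omega(M,M')\simeq\Ext^i_\CO(M,M')$, naturally in $M$ and $M'$.
\end{prop}

\begin{proof}
The functor $\Omega$ is exact in each variable and $H^0\Omega=\Hom_\CO$. By
(\ref{lowest}), we have $H^{>0}\Omega(\Delta(E),\nabla(F))=0$. So,
$\Hom_\CO(P,I)\to\Omega(P,I)$ is a quasi-isomorphism for $P$ projective and $I$
injective. Given a finite projective resolution $P^\bullet$ of $M$ and a finite
injective resolution $I^\bullet$ of $M'$, we obtain quasi-isomorphisms
$\Omega(M,M')\to\Omega(P^\bullet,I^\bullet)\leftarrow
\Hom_\CO(P^\bullet,I^\bullet)$.
\end{proof}

\subsection{K\"ahler identities}
Let $L$ and $L'$ be simple objects with their harmonic metrics, and let
$\Omega=\Omega(L,L')$. It is a Hilbert space, the monomials of $\Lambda$ being
orthonormal. We have $(a^\ell)^*=(a^*)^\ell$ and $(a^r)^*=(a^*)^r$.

Put $\theta^c=\sum_i(y_i^*\xi_i-x_i^*\eta_i)$ and
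$D^c\varphi=\theta^c\varphi-(-1)^{\deg\varphi}\varphi\theta^c$.

\begin{lemma}
We have $(D^c)^2=0$ and $\{D,D^c\}=0$.
\end{lemma}

\begin{proof}
By (\ref{real}), we have $(\theta^c)^2=-\kappa(\bar h)$, which is central by Lemma
\ref{central}. Furthermore, $\{\theta,\theta^c\}$ is equal to
$$\sum_{i,j}\Bigl([x_i,y_j^*]\xi_i\xi_j-[x_j,y_i^*]^*\eta_i\eta_j
+\bigl([x_j^*,x_i]-[y_j,y_i^*]\bigr)\xi_i\eta_j\Bigr).$$
This is zero by (H1) and (H2).
\end{proof}

We decompose $D^c=D_0^c+D_1^c$ according to the level:
$$D_0^c=-\partial_\ell^*-d_r^*\quad\text{and}\quad
D_1^c=\sum_i\bigl((y_i^*)^\ell\xi_i+(x_i^*)^r\eta_i\bigr).$$
Let $\square=\{D_0,D_0^*\}$. Let $\omega=\sum_i\xi_i\eta_i$, a nilpotent operator on
$\Omega$ that raises the level by $1$.

\begin{lemma}
\label{kahler}
We have
$$\{D_0,D_0^c\}=\{D_0,D_0^{c*}\}=0,\qquad\{D_0^c,D_0^{c*}\}=\square,$$
$$D-D_0^{c*}=e^\omega(D_0-D_0^{c*})e^{-\omega},\qquad
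D^c+D_0^*=e^\omega(D_0^c+D_0^*)e^{-\omega}.$$
\end{lemma}

\begin{proof}
The operators with index $\ell$ and their adjoints anticommute with the operators
with index $r$ and their adjoints. So, the second part of Lemma \ref{local}, for
$L'$ and (after transposition) for $L$, gives $\{D_0,D_0^c\}=0$ and
$\{D_0^c,D_0^{c*}\}=\square$.

We have $\{D_0,D_0^{c*}\}=\{d_r,\partial_r\}-\{d_\ell,\partial_\ell\}$. On
$\Hom_W(C_m(L),C_m(L'))$, the two terms are the compositions with $m-z$ on the
right and on the left. They are equal, because $z\in\BC W$.

Finally, $\omega$ commutes with the $\xi_i$'s and $\eta_i$'s, while
$[\omega,\eta_i^*]=\xi_i$ and $[\omega,\xi_i^*]=-\eta_i$. So, $\omega$ commutes with
$D_0$, $D_1$, $D_0^c$ and $D_1^c$, and we have $[\omega,-D_0^{c*}]=D_1$ and
$[\omega,D_0^*]=D_1^c$. The last two formulas follow.
\end{proof}

\subsection{Formality}
The conjugation by $e^\omega$ plays below the role of the localization theorem in
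equivariant cohomology.

\begin{thm}
\label{ddc}
We have $\rk D=\rk D_0$ on $\Omega(L,L')$. As a module over the exterior algebra on
$D$ and $D^c$, the space $\Omega(L,L')$ is the direct sum of a free module and of
a module on which $D$ and $D^c$ vanish.
\end{thm}

\begin{proof}
Let $\rho=\rk\square$. By Lemma \ref{kahler}, the self-adjoint operator $\square$
commutes with $D_0$, $D_0^c$ and their adjoints. These four operators vanish on
$\ker\square$, by positivity. On any other eigenspace, they satisfy the relations
of the Clifford algebra of a non-degenerate quadratic space of dimension $4$. So,
$$\rk D_0=\rk D_0^c=\rho/2\quad\text{and}\quad\rk D_0D_0^c=\rho/4.$$
The operators $D_0-D_0^{c*}$ and $D_0^c+D_0^*$ have square zero, and their
anticommutators with $D_0^*$ and $D_0^{c*}$ respectively are equal to $\square$. So,
they have rank $\rho/2$ as well.

The rank of an operator on a graded space is at least that of its highest
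homogeneous component, and at least that of its lowest one. We use this for the
level, then for the degree, and we apply Lemma \ref{kahler}:
$$\rho/2=\rk D_0\le\rk D\le\rk(D-D_0^{c*})=\rk(D_0-D_0^{c*})=\rho/2.$$
So, $\rk D=\rho/2$. In the same way, $\rk D^c=\rho/2$. We also have
$\rk DD^c\ge\rk D_0D_0^c=\rho/4$.

The exterior algebra is self-injective, with socle spanned by $DD^c$. So,
$\Omega$ has a free direct summand of rank $\rk DD^c$. On that summand, $D$ and
$D^c$ already have rank at least $\rho/2$. They must vanish on a complementary
submodule.
\end{proof}

\begin{cor}
\label{formal}
Let $L$ be the direct sum of the simple objects of $\CO$. Then, the dg algebra
$\Omega(L,L)$ is formal.
\end{cor}

\begin{proof}
We argue as in \cite{DGMS}. Since $D^c$ is a derivation, we have morphisms of dg
algebras
$$(\Omega(L,L),D)\leftarrow(\ker D^c,D)\to(\ker D^c/\operatorname{im}D^c,D).$$
On a free module over the exterior algebra, the three complexes are acyclic. On a
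module where $D=D^c=0$, they coincide. By Theorem \ref{ddc}, both maps are
quasi-isomorphisms and the last differential is zero.
\end{proof}

\begin{cor}
\label{surj}
Given $L(E)$ and $L'$ simple objects of $\CO$, the canonical maps
\begin{align*}
\Ext^i(L(E),L')&\to\Ext^i(\Delta(E),L'),\\
\Ext^i(L',L(E))&\to\Ext^i(L',\nabla(E))
\end{align*}
are surjective for all $i$.
\end{cor}

\begin{proof}
Let $\Omega=\Omega(L(E),L')$. Its lowest level is
$\Omega_{c_E}=\Hom_W(E,C_{c_E}(L'))$. By (\ref{lowest}) and Proposition \ref{ext},
the first map is induced by the projection $\Omega\to\Omega_{c_E}$. The equality
$\rk D=\rk D_0$ means that $\dim H^*(\Omega,D)=\sum_m\dim H^*(\Omega_m,D_0)$. So, the
spectral sequence of the filtration by levels degenerates, and the projection is
surjective on cohomology. The second map is treated in the same way.
\end{proof}

\section{Koszul gradings}
\label{seckoszul}

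\subsection{The Koszul property}
Let $P$ be the direct sum of the projective covers $P(E)$ of the simple objects
of $\CO$, and let $A=\End_\CO(P)^\opp$. We identify $\CO$ with $A\mMod$.

\begin{thm}
\label{koszul}
The algebra $A$ has a grading for which it is standard Koszul.
\end{thm}

\begin{proof}
The passage from formality to the Koszul property is classical. We give the
details. Let $L$ be the direct sum of the simple objects, let
$\CE=H^*\Omega(L,L)$ and let $k=\CE^0$, a product of copies of $\BC$.

Given $M\in\CO$, we have a dg module $\Phi M=\Omega(M,L)$ over $\Omega(L,L)$.
Composition gives a map
$$\Omega(M,M')\to\BR\!\Hom_{\Omega(L,L)}(\Phi M',\Phi M).$$
It is a quasi-isomorphism when $M'$ is simple, hence for all $M'$ by induction on
the length. By Corollary \ref{formal}, the derived category of $\Omega(L,L)$ is
equivalent to the derived category $D(\CE)$ of dg modules over $\CE$.

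The image of $\Phi P$ is a dg module $X$ with cohomology $k$, in degree $0$. Write
$X^0=B\oplus k\oplus C$ as a $k$-module, where $B$ consists of the boundaries and
$B\oplus k$ of the cycles. Then, $k\oplus C\oplus X^{>0}$ is a dg submodule
quasi-isomorphic to $X$, and $C\oplus X^{>0}$ is an acyclic dg submodule of it. So,
$X\simeq k$ in $D(\CE)$. We deduce that
$$\End_{D(\CE)}(k)\simeq A\quad\text{and}\quad
\Hom_{D(\CE)}(k,k[s])=0\ \text{ for }s\neq0.$$

Let $\cdots\to\CE\otimes_kU_1\to\CE\otimes_kU_0$ be a minimal graded projective
resolution of $k$. Its total complex is a cofibrant resolution of $k$, and the
differential of $\Hom_\CE(\CE\otimes_kU_\bullet,k)$ is zero. So, the part of degree
$j$ of $U_i$ contributes to $\Hom_{D(\CE)}(k,k[i-j])$. It follows that $U_i$ is
concentrated in degree $i$. Thus, $\CE$ is Koszul and $A$ is isomorphic to the
Yoneda algebra $\bigoplus_i\Ext^i_\CE(k,k)$. The Yoneda algebra of a Koszul algebra
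with finite dimensional components is Koszul \cite[Theorem 1.2.5]{BGS}. This gives
the grading on $A$.

The module $\Delta(E)$ is the quotient of $P(E)$ by the images of all maps
$P(F)\to P(E)$ with $F\not\le E$. So, it is graded, and $\Delta(E)\to L(E)$ is
homogeneous. By Corollary \ref{surj}, $\Ext^i(\Delta(E),L)$ is a graded quotient of
$\Ext^i(L(E),L)$, which lives in a single internal degree since $A$ is Koszul.
Hence, the minimal projective resolution of $\Delta(E)$ is linear. The dual
argument applies to $\nabla(E)$.
\end{proof}

\subsection{Characters}
Put
\begin{align*}
d_{E,F}(v)&=\sum_i[\rad^i\Delta(E)/\rad^{i+1}\Delta(E):L(F)]\,v^i,\\
p_{E,F}(v)&=\sum_i\dim\Ext^i(\Delta(E),L(F))\,v^i.
\end{align*}

\begin{cor}
\label{inversion}
In the Grothendieck group of graded $A$-modules, where $v$ is the shift of
grading, we have
$$[\Delta(E)]=\sum_Fd_{E,F}(v)[L(F)]\quad\text{and}\quad
[L(F)]=\sum_Ep_{E,F}(-v)[\Delta(E)].$$
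\end{cor}

\begin{proof}
The algebra $A$ is generated in degrees $0$ and $1$, and $\Delta(E)$ is generated
in degree $0$. So, its radical filtration is given by the grading, whence the
first formula.

Standard and costandard objects give dual bases for the graded Euler form. Since
$\nabla(E)$ has a linear injective resolution, the coefficient of $[\Delta(E)]$ in
$[L(F)]$ is $\sum_i(-v)^i\dim\Ext^i(L(F),\nabla(E))$. By (\ref{lowest}), the
dimensions of $\Ext^i(L(F),\nabla(E))$ and $\Ext^i(\Delta(E),L(F))$ are the
multiplicities of $E$ in the degree $i$ homology of $C_{c_E}(L(F))$, for $\partial$
and for $d$. They are equal, because $d$ and $\partial$ have the same Laplacian
(Lemma \ref{local}).
\end{proof}

\section{$q$-Schur algebras}
\label{secschur}

\subsection{Covers}
\label{seccovers}
Let $R=\BC[[t]]$, with field of fractions $\BK$. We deform $h$ to $(1+t)h$ and put
$$u_{H,j}=\exp 2i\pi\bigl((1+t)h_{H,j}+j/e_H\bigr)\in R^\times.$$
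For a given $H$, these elements are distinct. Let $\BH$ be the quotient of the
group algebra over $R$ of the braid group of $W$ by the relations
$\prod_j(\sigma_H-u_{H,j})=0$, where $\sigma_H$ is a generator of the monodromy
around $H$. It is free of rank $|W|$ over $R$ \cite{Et2}.

Let $\CO_R$ be the category $\CO$ over $R$ at the parameter $(1+t)h$. It is a
highest weight category over $R$, with standard objects $\Delta_R(E)$, and its
reduction modulo $t$ is $\CO(h)$ \cite[Theorem 5.2]{Rou}. We need three known
results.

\smallskip
(a) There is a projective object $P_{\KZ}$ of $\CO_R$ with
$\End(P_{\KZ})^\opp=\BH$. The functor $\KZ=\Hom(P_{\KZ},-)$ is fully faithful on
projective objects. The full twist, a central element of $\BH$, acts on
$\KZ(\Delta_R(E))$ by $\exp(2i\pi(1+t)c_E)$. In rank one, $\KZ(\Delta_R(\det^j))$ is
free of rank one over $R$, with $\sigma_H$ acting by $u_{H,j}$. See
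\cite[\S 5]{GGOR} and \cite[\S 3.2.2, Proposition 4.36 and \S 5.2.1]{Rou}.

\smallskip
(b) Given $H\in\CA$, there are exact biadjoint functors $\Ind$ and $\Res$ between
the categories $\CO_R$ of $W_H$ and of $W$. The functor $\KZ$ takes $\Ind$ to the
induction of Hecke algebra modules. An object of $\CO(h)$ is killed by $\Res$ if
and only if its support in $V$ does not contain $H$. See \cite{BeEt,Sh}, and
\cite[\S 6]{RSVV} for the deformed setting.

\smallskip
The full twist separates $\BK\Delta_R(E)$ and $\BK\Delta_R(F)$ when $c_E\neq c_F$.
When $c_E=c_F$ and $E\neq F$, the two are not comparable. So, $\BK\CO_R$ is split
semi-simple and $\KZ$ identifies $\Irr(W)$ with $\Irr(\BK\BH)$. The numbers $c_E$,
hence the order on $\Irr(\BK\BH)$, can be read off from the eigenvalues of the
full twist in $\BH$.

\smallskip
(c) Let $Q$ be a projective object of $\CO_R$ with $P_{\KZ}$ as a summand. Let
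$B=\End(Q)^\opp$, let $\Psi=\Hom(Q,-)$ and let $\Psi'$ be the right adjoint of
$\Psi$. Given $I\subset\Irr(\BK B)=\Irr(W)$, let $B^I$ be the intersection of $B$
with the sum of the isotypic components of $\BK B$ indexed by $I$. Assume that,
modulo $t$, the unit $M\to\Psi'\Psi M$ is an isomorphism for all
$\Delta$-filtered $M\in\CO(h)$. Then, $\Psi$ induces isomorphisms on $\Hom$ and
$\Ext^1$ between $\Delta$-filtered objects of $\CO_R$, and $B^{\ge E}/B^{>E}$ is a
non-zero direct sum of copies of $\Psi\Delta_R(E)$
\cite[Propositions 4.40, 4.42 and Lemma 4.48]{Rou}.

\subsection{Construction}
\subsubsection{}
Given $H\in\CA$, we write $k\succeq j$ if $u_{H,k}\equiv u_{H,j}\pmod t$ and
$h_{H,j}-h_{H,k}\ge0$. Note that the first condition makes this difference
rational. We put
$$M_{H,j}=\BH\Big/\BH\prod_{k\succeq j}(\sigma_H-u_{H,k})\quad\text{and}\quad
B=\End_\BH\Bigl(\BH\oplus\bigoplus_{H\in\CA/W,\,j}M_{H,j}\Bigr)^\opp.$$
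Let $e\in B$ be the projection onto the summand $\BH$, so that $eBe=\BH$.

\begin{prop}
\label{faithful}
There is a projective object $Q$ of $\CO_R$ such that $B\simeq\End(Q)^\opp$, the
summand of $Q$ given by $e$ is $P_{\KZ}$, and the assumption of {\rm (c)} holds.
\end{prop}

\begin{proof}
Consider first the group $W_H$, acting on $H^\perp$. Its Hecke algebra
$R[\sigma]/\prod_k(\sigma-u_{H,k})$ is a product of local rings. Let $P'$ be the
summand of $P_{\KZ}$ given by the factor containing the eigenvalue $u_{H,j}$. It is
filtered by the $\Delta_R(\det^k)$ with $u_{H,k}\equiv u_{H,j}\pmod t$, each
occurring once. We have $c_{\det^k}=e_Hh_{H,k}$. So, these characters are totally
ordered, and $\det^k\ge\det^j$ if and only if $k\succeq j$.

Let $P_{H,j}$ be the submodule of $P'$ filtered by the $\Delta_R(\det^k)$ with
$k\succeq j$. By (\ref{lowest}), standard objects have projective dimension at
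most $1$ in rank one. Since $P'/P_{H,j}$ is $\Delta$-filtered, $P_{H,j}$ is
projective modulo $t$, hence projective. It maps onto $\Delta_R(\det^j)$, so
$\bigoplus_jP_{H,j}$ is a progenerator. The module $\KZ(P_{H,j})$ is the pure
submodule of $\KZ(P')$ where $\sigma$ has the eigenvalues $u_{H,k}$ for
$k\succeq j$. It is isomorphic to $R[\sigma]/\prod_{k\succeq j}(\sigma-u_{H,k})$.

We return to $W$ and put $Q=P_{\KZ}\oplus\bigoplus_{H,j}\Ind P_{H,j}$. By (b), this
is projective and $\KZ(\Ind P_{H,j})\simeq M_{H,j}$. By (a), we have
$\End(Q)^\opp\simeq B$.

We work now modulo $t$. Let $M$ be $\Delta$-filtered and let $X\in\CO(h)$ with
$\Psi X=0$. Then, $X$ is killed by $\KZ$ and by all the functors $\Res$, so its
support has codimension at least $2$. Since $M$ is free over $\BC[V]$, we have
$\Hom(X,M)=0$ and every extension of $X$ by $M$ splits over $\BC[V]$. The
$\BC[V]$-torsion of such an extension is an $\BA$-submodule that maps
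isomorphically to $X$. So, $\Ext^1(X,M)=0$.

The kernel and the cokernel of $M\to\Psi'\Psi M$ are killed by $\Psi$. So, this map
is a split injection. By adjunction, $\Psi'\Psi M$ has no non-zero submodule
killed by $\Psi$, and the map is an isomorphism.
\end{proof}

\subsubsection{}
By (c), the $B$-module $B^{\ge E}/B^{>E}$ has a unique indecomposable summand, up
to isomorphism. We denote it by $S(E)$.

Let $F_1,\ldots,F_r$ be the elements of $\Irr(W)$ greater than $E$, numbered so
that $F_i<F_j$ implies $i<j$. Put $Y_0=S(E)$. Given $Y_{i-1}$, choose $m_i$
generators of the $R$-module $\Ext^1_B(Y_{i-1},S(F_i))$ and let
$$0\to S(F_i)^{m_i}\to Y_i\to Y_{i-1}\to0$$
be the extension they define. Put $Y(E)=Y_r$ and $Y=\bigoplus_EY(E)$.

\begin{defi}
The {\em $q$-Schur algebra} of $(W,h)$ is
$\CS(W,h)=\BC\otimes_R\End_B(Y)^\opp$.
\end{defi}

Only the Hecke algebra $\BH$ enters this construction. The choices made do not
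affect the Morita equivalence class, by the next Theorem.

\subsection{Comparison}

\begin{thm}
\label{main}
Let $W$ be a finite complex reflection group and let $h$ be any parameter. There
is an equivalence $\CO(h)\simeq\CS(W,h)\mMod$. It sends $\Delta(E)$ to
$\BC\otimes_R\Hom_B(Y,S(E))$ and it identifies $\KZ$ with the tensor product by
the bimodule $\BC\otimes_ReY$.

The algebra $\CS(W,h)$ is quasi-hereditary, with those standard modules, and it is
Morita equivalent to a standard Koszul algebra.
\end{thm}

\begin{proof}
By Proposition \ref{faithful} and (c), we have $S(E)\simeq\Psi\Delta_R(E)$ and
$Y_i\simeq\Psi P_i$, where $P_i$ is obtained from $P_0=\Delta_R(E)$ by the
corresponding extensions in $\CO_R$.

The group $\Ext^1(\Delta_R(F),\Delta_R(F'))$ vanishes unless $F<F'$. It follows that
$\Ext^1(P_i,\Delta_R(F_i))=0$, that this vanishing persists at the later steps, and
that $\Ext^1(P_r,\Delta_R(F))=0$ for all $F$. A $\Delta$-filtered object with that
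property is projective \cite[Lemma 4.22]{Rou}. Also, $P_r$ maps onto
$\Delta_R(E)$.

So, $Y\simeq\Psi\tilde P$ for a progenerator $\tilde P$ of $\CO_R$, and
$\End_B(Y)\simeq\End(\tilde P)$. The functor $\Hom(\tilde P,-)$ is an equivalence
from $\CO_R$ to $\End_B(Y)^\opp\mMod$. It sends $\Delta_R(E)$ to $\Hom_B(Y,S(E))$,
and it takes $\KZ=e\Psi$ to the tensor product by $eY$. We obtain the equivalence
by reduction modulo $t$. The last assertion is Theorem \ref{koszul}, applied to
each summand of $\CO(h)$.
\end{proof}

\begin{rem}
In the situations of \cite[Theorems 6.8 and 6.11]{Rou}, the algebra $\CS(W,h)$ is
Morita equivalent to the $q$-Schur algebra of Dipper-James or of
Dipper-James-Mathas, since both describe $\CO(h)$.
\end{rem}

For $G(d,1,n)$, gradings on Hecke algebras were constructed by Brundan and
Kleshchev \cite{BrKl}. Up to Morita equivalence, they exist in general.

\begin{cor}
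The Hecke algebra of $W$ over $\BC$, at arbitrary non-zero parameters, is Morita
equivalent to a non-negatively graded algebra whose component of degree $0$ is
semi-simple.
\end{cor}

\begin{proof}
For a suitable $h$, this algebra is the endomorphism ring of a projective object
of $\CO(h)$, by (a). So, it is Morita equivalent to $e'Ae'$, where $A$ is the
Koszul basic algebra of $\CO(h)$ and $e'$ is an idempotent of degree $0$.
\end{proof}

\end{document}
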